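\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\baselineskip=15.5pt

\title[Affine connections and the fundamental group]{Holomorphic affine connections and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

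\subjclass[2020]{53B05, 53C56, 32Q55, 32J18}

\keywords{Holomorphic affine connection, holomorphic Riemannian metric, Killing fields, orbifold base, fundamental group}


\begin{abstract}
We show that the fundamental group of any compact complex manifold carrying a holomorphic affine connection has a finite dimensional complex representation with infinite image. We also construct a compact holomorphic Riemannian manifold which is not locally homogeneous, and a simply connected compact complex manifold with trivial canonical bundle carrying a holomorphic rigid geometric structure of affine type.
\end{abstract}

\maketitle

\section{Introduction}

A {\it holomorphic affine connection} on a complex manifold $X$ is a holomorphic connection on the tangent bundle $TX$. One example is the Levi-Civita connection of a {\it holomorphic Riemannian metric}, that is, of an everywhere nondegenerate holomorphic section of ${\rm S}^2T^*X$. Throughout, $X$ is connected and of positive dimension.

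Few compact manifolds carry such a connection. The K\"ahler ones are finitely covered by tori \cite{IKO}. Non-K\"ahler examples include the compact quotients of complex Lie groups by lattices, Ghys' deformations of quotients of ${\rm SL}(2,\CC)$ \cite{Gh}, the linear Hopf manifolds, and the principal elliptic bundles with odd first Betti number over curves of genus at least two. In the last two families the canonical bundle has infinite order, so there is no holomorphic Riemannian metric. As part of a conjecture on Cartan geometries, Dumitrescu and McKay made the following prediction.

\begin{conjecture}[\cite{DM}]\label{con}
A compact complex manifold with finite fundamental group admits no holomorphic affine connection.
\end{conjecture}

Beyond the K\"ahler case, the closest earlier results are these:
\begin{itemize}
\item Dumitrescu and McKay proved the conjecture in algebraic dimension zero \cite{DM}.

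\item Biswas and Dumitrescu proved that a holomorphic Riemannian metric forces the fundamental group to be infinite \cite{BD1}.

\item When the canonical bundle is trivial, Biswas, Cao, Dumitrescu and Guenancia treated threefolds, manifolds in Fujiki's class $\mathcal C$, and manifolds of algebraic dimension at most one \cite{BCDG}.

\item Again for trivial canonical bundle, Biswas and Dumitrescu treated the case where $TX$ is semistable for a Gauduchon metric, and the case where $h^0(TX)=h^0(T^*X)$ \cite{BD2}.
\end{itemize}
The last two items apply to all rigid geometric structures of affine type.

Our main result settles Conjecture \ref{con} in a stronger form (see Theorem \ref{main}):

{\it If a compact complex manifold $X$ admits a holomorphic affine connection, then for some $k$ there is a homomorphism $\pi_1(X)\longrightarrow {\rm GL}(k,\CC)$ with infinite image.}

This improves the main theorem of \cite{BD1} in two ways. The metric is replaced by an arbitrary connection, with no condition on the canonical bundle or on the algebraic dimension. The conclusion is also stronger, even for metrics. For instance, since finitely generated linear groups are residually finite, $X$ has connected finite unramified covers of arbitrarily large degree.

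Two conjectures in \cite{BD1} suggest other ways of extending the theorem proved there. Conjecture 1.1 of that paper says that holomorphic Riemannian metrics on compact manifolds are locally homogeneous, which is true in dimension three \cite{Du2}. Its Conjecture 1.2 predicts in particular an infinite fundamental group whenever the canonical bundle is trivial and there is a rigid structure of affine type; this prediction is repeated in \cite{BCDG,BD2}. Both conjectures fail (see Theorems \ref{ex1} and \ref{ex2}):

{\it In each dimension at least five, some compact complex manifold carries a holomorphic Riemannian metric which is not locally homogeneous. Some simply connected compact complex fivefold with trivial canonical bundle carries a holomorphic rigid geometric structure of affine type.}

The main theorem is proved by contradiction. In Section \ref{s2} we pass to the directions transverse to the common kernel of all covariant tensors, and consider an abelian algebra of transverse Killing fields. In Section \ref{s3} we show that its orbits define a fibration of $X$ over an orbifold of general type. In Section \ref{s4} the connection gives a relation between Chern classes on this orbifold, and Simpson's theorem then produces a representation. Section \ref{s5} contains the two examples.

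\section{Covariant tensors and transverse Killing fields}\label{s2}

Let $\nabla$ be a torsion-free holomorphic affine connection with curvature $R$. A {\it Killing field} is a local holomorphic vector field whose flow preserves $\nabla$. The Lie derivative of a tensor is $L_Y\sigma=\nabla_Y\sigma-(\nabla Y)\cdot\sigma$, where endomorphisms act on tensors as derivations. We use two classical facts, which go back to Nomizu \cite{No}; see \cite{Am}, \cite[Section 1.6]{Gr} and \cite{Me} for versions covering connections.
\begin{enumerate}
\item[(K1)] The Killing fields form a local system of finite rank.

\item[(K2)] Let $v$ be a tangent vector at $x$, and $S$ an endomorphism of the tangent space at $x$. If $\nabla_v\sigma=S\cdot\sigma$ at $x$ for $\sigma=R,\nabla R,\nabla^2R,\ldots$, then there is a Killing field $Y$ near $x$ with $Y(x)=v$ and $(\nabla Y)(x)=S$.
\end{enumerate}

Until the end of Section \ref{s4}, $X$ is a compact complex manifold with a holomorphic affine connection $\nabla$. Subtracting half of the torsion, we make $\nabla$ torsion-free.

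\begin{definition}
A {\it covariant tensor} is a global holomorphic section of $(T^*X)^{\otimes m}$ with $m\geq 1$. A vector {\it annihilates} it if the contraction in each of the $m$ slots is zero. We denote by $\cF_x\subset T_xX$ the space of vectors annihilating all covariant tensors.
\end{definition}

\begin{lemma}\label{kernel}
The spaces $\cF_x$ form an integrable subbundle $\cF\subset TX$ preserved by $\nabla$. The induced connection on $Q=TX/\cF$ is the pull-back of a torsion-free affine connection on each local leaf space $U$ of $\cF$. Every global holomorphic section of $Q^{\otimes a}\otimes (T^*X)^{\otimes b}$ is locally the pull-back of a tensor on $U$.
\end{lemma}

\begin{proof}
Let $c$ be a holomorphic disc in $X$, and $v$ a parallel field along $c$ with $v(0)\in\cF_{c(0)}$. Consider all functions $\tau(w_1,\ldots,v,\ldots,w_m)$ on the disc, with $\tau$ a covariant tensor and the $w_j$ parallel. The derivative of such a function is $(\nabla\tau)(c',w_1,\ldots,v,\ldots,w_m)$. Expanding $c'$ in a parallel frame expresses it as a combination, with holomorphic coefficients, of functions of the same kind. All these functions vanish at $0$, so by induction they vanish to infinite order. Thus $\cF$ is invariant under parallel transport. It is therefore a subbundle preserved by $\nabla$. Since the torsion is zero, $\cF$ is integrable, and the connection on $Q$ agrees along $\cF$ with the Bott connection.

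By the definition of $\cF$, the contraction maps $Q\longrightarrow (T^*X)^{\otimes (m-1)}$ given by the covariant tensors are jointly injective on each fiber. Applying one such map to each factor $Q$ of a tensor will be called {\it lowering indices}. Lowering the indices of a section $\sigma$ of $Q^{\otimes a}\otimes (T^*X)^{\otimes b}$ in all possible ways, we see that $\cF$ annihilates $\sigma$ in its $b$ covariant slots.

Applied to the curvature of $Q$, this shows that the connection descends to $TU$, where it is again torsion-free. Applied to $\sigma$ and $\nabla\sigma$, it shows that $\sigma$ descends to $U$.
\end{proof}

Global holomorphic sections of $Q^{\otimes a}\otimes (Q^*)^{\otimes b}$ will be called {\it transverse tensors}. They include the curvature $R$ of $Q$, and they are stable under $\nabla$. By (K1), the Killing fields of the local leaf spaces form a local system on $X$. Its sections are the {\it transverse Killing fields}.

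Our aim is to contradict the following hypothesis:
\begin{equation}\label{fin}
\text{every homomorphism $\pi_1(X)\longrightarrow {\rm GL}(k,\CC)$, $k\geq 1$, has finite image.}
\end{equation}
It implies that $b_1(X)=0$. It passes to finite unramified covers, by induction of representations.

\begin{lemma}\label{cover}
Assume \eqref{fin}. After replacing $X$ by a finite unramified cover, we have $Q\neq 0$, and every germ of transverse Killing field extends to a global section of $Q$.
\end{lemma}

\begin{proof}
The curvature of the connection induced on $K_X$ is a holomorphic two-form. If it is zero, then $K_X$ is flat, and so has finite order by \eqref{fin}. In either case there is a nonzero covariant tensor, so $Q\neq0$.

Choose a finite cover on which the rank of $\cF$ is minimal. On any further finite cover, the foliation $\cF$ is then the pull-back of this one. By \eqref{fin}, one of these covers trivializes the local system of transverse Killing fields.
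\end{proof}

{\it From here until the end of Section \ref{s4} we assume \eqref{fin} and the conclusions of Lemma~\ref{cover}.}

Let $\fa\subset H^0(X,Q)$ be the Lie algebra of transverse Killing fields which preserve every transverse tensor. It is abelian, because its elements are themselves transverse tensors. Let $E\subset Q$ be the saturation of the subsheaf generated by $\fa$, and let $\cG\subset TX$ be the inverse image of $E$. Put
$$
N=Q/E=TX/\cG,\qquad d={\rm rank}\,N.
$$
A covariant tensor annihilated by $\cG$ will be called {\it basic}.

Adjoining the Killing fields to a structure so as to obtain an abelian algebra is a device from \cite{DM,BD1}. The use of Rosenlicht's theorem in the next proof follows \cite{Gr,Du1}.

\begin{proposition}\label{invariants}
We have $d\geq 1$. There are meromorphic functions $u_1,\ldots,u_d$ on $X$ with $\cG=\bigcap_i\ker du_i$ at the general point, and a basic tensor $\tau_0\neq0$ such that all the tensors $u_i\tau_0$ are holomorphic.
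\end{proposition}

\begin{proof}
Suppose that $d=0$. Contract a nonzero covariant tensor with suitable elements of $\fa$ in all slots but one. This gives a nonzero holomorphic one-form $\beta$. The functions $\beta(Y)$, $Y\in\fa$, are constant, and $\fa$ is abelian and spans $Q$ generically. Hence $d\beta=0$. As $b_1(X)=0$, the form $\beta$ is the differential of a holomorphic function, which is absurd. So $d\geq1$.

Let $\mathcal R\longrightarrow X$ be the frame bundle of $Q$, and $G$ its structure group. A finite family of transverse tensors gives an equivariant holomorphic map $\Xi$ from $\mathcal R$ to a finite dimensional rational $G$-module. Choose the family so that the generic rank of $d\Xi$ is maximal, and let $\xi$ be a frame, over $x\in X$, at which this rank is attained. Then $\ker d\Xi_\xi$ kills the function on $\mathcal R$ defined by any transverse tensor.

Using the connection, identify $T_\xi\mathcal R$ with $T_xX\oplus\End(Q_x)$ in such a way that the derivative of $\sigma$ along $(v,S)$ is $\nabla_v\sigma-S\cdot\sigma$. Let $(v,S)\in\ker d\Xi_\xi$. By (K2) there is a transverse Killing field $Y$ with $Y(x)=v \bmod \cF_x$ and $(\nabla Y)(x)=S$. For every transverse tensor $\sigma$ and every $j$, the tensor $\nabla^jL_Y\sigma=L_Y\nabla^j\sigma$ vanishes at $x$. Thus $L_Y\sigma=0$, and $Y\in\fa$. Conversely, $\cF_x$ and $\fa$ give vectors in $\ker d\Xi_\xi$. So $\ker d\Xi_\xi$ projects onto $\cG_x$ for general $\xi$.

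The Zariski closure of $\Xi(\mathcal R)$ is an irreducible $G$-variety. By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset of it has a geometric quotient. Hence the differentials of its rational invariants cut out the tangent space to the orbit at the general point. These invariants define meromorphic functions on $X$, and the common kernel of their differentials is generically $\cG$. Choose $d$ of them with independent differentials, and write them as
$$
u_i=(h_i\circ\Xi)/(h_0\circ\Xi),
$$
where the $h_i$ are polynomials and $h_0\circ\Xi\neq0$.

For $0\leq i\leq d$, let $\sigma_i(\xi)\in\CC[G]$ be the function $g\longmapsto h_i(\Xi(\xi g))$. The maps $\sigma_i$ are equivariant, take values in a finite dimensional submodule of $\CC[G]$, and satisfy $\sigma_i=u_i\sigma_0$. This submodule is a sum of irreducible ones, each of which embeds in a space of tensors. Projecting to a suitable summand and lowering indices, we obtain a covariant tensor $\tau_0\neq 0$ with all $u_i\tau_0$ holomorphic. Any tensor with this property has positive degree, since $u_1$ is not constant. Take one of minimal degree. Its contractions with elements of $\fa$ vanish by minimality, so it is basic.
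\end{proof}

\section{Orbifold base and orbits of Killing fields}\label{s3}

Let $W$ be a projective manifold, and $\Delta=\sum b_jD_j$ a divisor with simple normal crossing support and rational coefficients $0\leq b_j<1$. On a Kawamata cover $\kappa:W'\longrightarrow W$ adapted to $\Delta$, the orbifold cotangent bundle $\kappa^*\Omega^1(W,\Delta)$ is locally generated by the pull-backs of the forms $z_j^{-b_j}dz_j$. We need the following theorem of Campana and P\u aun.

\begin{theorem}[{\cite[Theorem 1.3]{CP}}]\label{thCP}
If $K_W+\Delta$ is pseudo-effective, then every quotient $\mathcal Q$ of a tensor power of $\kappa^*\Omega^1(W,\Delta)$ satisfies $c_1(\mathcal Q)\cdot\kappa^*\alpha\geq0$ for all movable curve classes $\alpha$ on $W$.
\end{theorem}

If $b_j=1-1/m_j$ with integers $m_j$, the maps $(z_j)\longmapsto (z_j^{m_j})$ are the charts of a compact K\"ahler orbifold $\cW$. Its canonical class is $K_W+\Delta$, and its cotangent bundle pulls back to $\kappa^*\Omega^1(W,\Delta)$.

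\subsection{The orbifold base}

We use a version of Campana's orbifold base \cite{Ca}. Resolve the meromorphic map $(u_1,\ldots,u_d):X\dashrightarrow\mathbb P^d$ and take the Stein factorization. Then flatten \cite{Hi}, take a log resolution of the base, and normalize the pulled back family. The outcome is a pair of holomorphic maps
$$
X\stackrel{\nu}{\longleftarrow}X'\stackrel{f}{\longrightarrow}W.
$$
Here $X'$ is normal and compact, $\nu$ is bimeromorphic, $W$ is a projective manifold of dimension $d$, and $f$ is equidimensional with connected fibers. The divisor $f^*D$ is reduced for every prime divisor $D$ not contained in a fixed simple normal crossing divisor. We may take $W$ to dominate any given projective birational model. A meromorphic function on $X$ which is constant along $\cG$ comes from $W$.

Let $D\subset W$ be a prime divisor. Every component of $f^{-1}(D)$ maps onto $D$. Call $D$ {\it visible} if some component is not $\nu$-exceptional. In that case, let $m_D$ be the least multiplicity in $f^*D$ of such a component. If $D$ is invisible, let $m_D$ be the least multiplicity of any component. Put $\Delta=\sum(1-1/m_D)D$, and let $\cW$ be the associated orbifold.

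\begin{lemma}\label{descent}\mbox{}
\begin{enumerate}
\item A basic tensor descends to a holomorphic tensor on $\cW$.

\item A global section of $Q$ induces a meromorphic section of $T\cW$, and a global endomorphism of $Q$ preserving $E$ induces a meromorphic section of $\End(T\cW)$. Their poles lie on invisible divisors.

\item Let $k$ be a multiple of all the $m_D$. A meromorphic section of $k(K_W+\Delta)$ with poles only on invisible divisors pulls back to a basic tensor. In particular it has no poles.
\end{enumerate}
\end{lemma}

\begin{proof}
The objects in (1) and (2) induce tensors on $N$. Their coefficients in the meromorphic coframe $du_1,\ldots,du_d$ are invariant under $\cF$ and $\fa$. Hence they descend to meromorphic tensors on $W$. At a general point of a component of $f^{-1}(D)$ computing $m_D$, the map $f$ has the form $(z_1^{m_D},z_2,\ldots,z_d)$, so it lifts to a submersion onto a chart of $\cW$. Covariant tensors remain holomorphic when pulled back by $\nu$, which gives (1). If $D$ is visible, then $\nu$ is a local isomorphism at such a point, which gives (2).

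For (3) it suffices to check holomorphy along each prime divisor of $X$. This is clear if the divisor dominates $W$. Otherwise it dominates a visible divisor $D$, with multiplicity $e\geq m_D$. The order of the pull-back along it is then at least $k(e-1)-ke(1-1/m_D)\geq0$. The last assertion follows from (1).
\end{proof}

\begin{proposition}\label{big}
The model $W$ can be chosen so that
$$
K_W+\Delta\sim_{\QQ}P+F,
$$
where $P$ is the pull-back of an ample $\QQ$-divisor by a birational morphism $g:W\longrightarrow V$ onto a normal projective variety, $F$ is effective, and $g$ contracts the components of $F$ and all invisible divisors.
\end{proposition}

\begin{proof}
We first show that $K_W+\Delta$ is big, by an argument of Campana and P\u aun. Let $L$ be the least effective divisor on $W$ with ${\rm div}(u_i)+L\geq0$ for all $i$. It is big, so $L-A$ is pseudo-effective for some ample $\QQ$-divisor $A$. By Lemma \ref{descent}(1), $\tau_0$ and the $u_i\tau_0$ are holomorphic on $\cW$. Hence $\tau_0$ defines a nonzero map from $\cO(L)$ to $(T^*\cW)^{\otimes m}$, where $m$ is its degree. Put $c=md^{m-1}$.

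Suppose that $K_W+\Delta+tA$ is pseudo-effective, with $t\geq0$ rational. Represent $tA$ by a small rational multiple of a general very ample divisor, and add this to $\Delta$. The orbifold cotangent bundle becomes larger, so its $m$-th tensor power still contains the pull-back of $\cO(L)$. Apply Theorem \ref{thCP} to the quotient. By the duality between movable and pseudo-effective classes \cite{BDPP}, the class $c(K_W+\Delta+tA)-L$ is pseudo-effective. Thus $K_W+\Delta+(t-1/c)A$ is pseudo-effective. Start from a large multiple of $1/c$ and iterate. We find that $K_W+\Delta-A/c$ is pseudo-effective, so $K_W+\Delta$ is big.

By Lemma \ref{descent}, for divisible $k$ the space $H^0(W,k(K_W+\Delta))$ consists of the covariant tensors on $X$ which are meromorphic multiples of $(du_1\wedge\cdots\wedge du_d)^{\otimes k}$. It is therefore independent of the model. The log canonical ring of a projective klt pair is finitely generated \cite[Corollary 1.1.2]{BCHM}. Let $V$ be the Proj of this ring for $(W,\Delta)$, and repeat the construction with a model $W$ admitting a morphism $g$ to $V$.

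For sufficiently divisible $k$, the moving part of $|k(K_W+\Delta)|$ is the pull-back $kP$ of a very ample divisor on $V$. Let $kF$ be the fixed part. Then $H^0(jkP)=H^0(jk(K_W+\Delta))$ for all $j\geq1$. Let $D$ be a component of $F$ or an invisible divisor. Using Lemma \ref{descent}(3) in the second case, we get $H^0(jkP+D)=H^0(jkP)$ for all $j\geq1$. Hence $g_*\cO(D)=\cO_V$, and $D$ is contracted.
\end{proof}

Fix such a model. The divisors contracted by $g$ will be called {\it null}; they satisfy $D\cdot P^{d-1}=0$. Degrees and slopes on $\cW$ are computed with $P^{d-1}$. The slope of $T\cW$ is $-P^d/d<0$.

\subsection{A Bochner principle}

The first part of the next lemma is essentially due to Guenancia and Taji \cite{GT}. We prove both parts together, by the method of approximate K\"ahler--Einstein metrics of Enoki \cite{En} and Guenancia \cite{Gu}, using Tsuji's barrier argument \cite{Ts}.

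\begin{lemma}\label{bochner}\mbox{}
\begin{enumerate}
\item The bundle $T\cW$ is semistable.

\item The meromorphic endomorphisms of $T\cW$ with poles only on null divisors form a commutative algebra without nonzero nilpotent elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Smoothness is meant in the orbifold sense, and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$. Fix a K\"ahler form $\omega_0$ and a semipositive form $\theta\in c_1(P)$. By Kodaira's lemma there is a function $\psi\leq0$, smooth outside a divisor and tending to $-\infty$ along it, with $\theta+dd^c\psi\geq c\,\omega_0$ for some $c>0$. Choose $k$ with $kF$ integral, a section $s$ with divisor $kF$, and a Hermitian metric on $\cO(kF)$, with curvature $k\Theta$. Let $dV$ be a volume form with $dd^c\log dV=\theta+\Theta$.

For $t,\varepsilon\in(0,1]$, the theorem of Aubin and Yau \cite{Au,Ya} (see \cite{Fa} for orbifolds) gives a K\"ahler form $\omega=\theta+t\omega_0+dd^c\varphi$ with
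$$
\omega^d=e^\varphi(|s|^2+\varepsilon)^{1/k}dV.
$$
Below, $C$ denotes constants independent of $t$ and $\varepsilon$. Put $\chi=\varepsilon/(|s|^2+\varepsilon)$. Then
\begin{equation}\label{ric}
\Ric\omega+\omega=t\omega_0-\Theta_\varepsilon,\qquad
\Theta_\varepsilon=\Theta+\tfrac1k dd^c\log(|s|^2+\varepsilon)\geq-C\chi\omega_0.
\end{equation}

The total volumes are bounded, so Jensen's inequality gives $\int\varphi\,\omega_0^d\leq C$. Since $dd^c\varphi\geq-C\omega_0$, we get $\varphi\leq C$, and so $\omega^d\leq C\omega_0^d$. At a minimum of $\varphi-\psi$ we have $\omega\geq c\,\omega_0$, hence $\varphi\geq-C$. Thus $\varphi-\psi\geq-C$ everywhere.

As $\Ric\omega\leq C\omega_0$, the Aubin--Yau inequality gives $\Delta_\omega\log\tr_{\omega_0}\omega\geq-C\tr_\omega\omega_0$. Therefore, for a large constant $C_1$,
$$
\Delta_\omega\big(\log\tr_{\omega_0}\omega-C_1(\varphi-\psi)\big)\geq\tr_\omega\omega_0-C_1d.
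$$
At a maximum of the function in parentheses, $\tr_\omega\omega_0$ is bounded. So is $\tr_{\omega_0}\omega$, because $\omega^d\leq C\omega_0^d$. It follows that $\omega\leq Ce^{-C_1\psi}\omega_0$. The same argument, with $\psi$ replaced by $0$ and $c$ by $t$, gives $\omega\leq C_t\omega_0$ with $C_t$ independent of $\varepsilon$.

By the last bound and dominated convergence, we can choose $\varepsilon=\varepsilon(t)\leq t$ with $\int\chi\,\omega_0\wedge\omega^{d-1}\leq t$. Call the resulting metric $\omega_t$, and put $\rho_t=\Ric\omega_t+\omega_t$. By \eqref{ric}, $\rho_t$ is the difference of the semipositive forms $(t+C\chi)\omega_0$ and $\Theta_\varepsilon+C\chi\omega_0$. Their integrals against $\omega_t^{d-1}$ tend to zero with $t$, since $F\cdot P^{d-1}=0$. Hence
\begin{equation}\label{L1}
\int|\rho_t|_{\omega_t}\,\omega_t^d\longrightarrow0.
\end{equation}
Let $W^*$ be the complement of $\Delta$, of the null divisors and of the poles of $\psi$. On compact subsets of $W^*$, the potentials are bounded and the $\omega_t$ are uniformly equivalent to $\omega_0$. By the Evans--Krylov and Schauder estimates, a subsequence converges smoothly on $W^*$ to a K\"ahler metric $\omega_*$ with $\Ric\omega_*=-\omega_*$.

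Let $\mathcal V$ be either $(T\cW)^{\otimes a}$, or $\End(T\cW)\oplus\cO$, in which case we put $a=0$. For the metric induced by $\omega_t$, its mean curvature is $-a\,{\rm Id}+O(|\rho_t|)$. Let $L\subset\mathcal V$ be a saturated subsheaf of rank one. The Chern--Weil formula for $L$, together with \eqref{L1} and Fatou's lemma, gives
\begin{equation}\label{CW}
d\cdot\deg L+\int_{W^*}|{\rm II}_L|^2\,\omega_*^d\leq-aP^d.
\end{equation}
Here ${\rm II}_L$ is the suitably normalized second fundamental form of $L$ for $\omega_*$, defined where $L$ is a subbundle. Applying this to the determinant of a subsheaf of $T\cW$ of rank $a$ proves~(1).

Let $\Phi$ be an endomorphism as in (2). The saturated subsheaf spanned by $(\Phi,1)$ has nonnegative degree, so it is parallel by \eqref{CW}. This means that $\Phi$ is parallel for $\omega_*$. The curvature $\mathsf R(v,\overline w)v'$ of $\omega_*$ is symmetric in $v,v'$ and commutes with parallel endomorphisms. For two of these, $\Phi$ and $\Psi$, we obtain
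$$
\Phi\Psi\,\mathsf R(v,\overline w)v'=\mathsf R(\Phi v,\overline w)\Psi v'=\Psi\Phi\,\mathsf R(v,\overline w)v'.
$$
The values of $\mathsf R$ span the tangent space, because the Ricci curvature is nondegenerate. So all parallel endomorphisms commute. In particular $\Phi$ commutes with its adjoint, and hence is semisimple.
\end{proof}

\subsection{Regularity of the fibration}

\begin{lemma}\label{second}
There are global endomorphisms $p_1,\ldots,p_\ell$ of $Q$ and homomorphisms $\lambda_i:E\longrightarrow\cO_X$ with the following properties. Each $p_i$ preserves $E$ and induces a nonzero endomorphism of $N$. We have $p_ip_j=\delta_{ij}p_i$. For all local sections $e$ of $E$ and $Z$ of $TX$,
\begin{equation}\label{sff}
\nabla_Ze-\sum_i\lambda_i(e)\,p_iZ\in E.
\end{equation}
\end{lemma}

\begin{proof}
A nonzero meromorphic vector field on $\cW$ with poles on null divisors would span a subsheaf of nonnegative degree. This is excluded by Lemma \ref{bochner}(1). So by Lemma \ref{descent}(2), every global section of $Q$ lies in $E$. A global endomorphism of $Q$ maps $\fa$ to global sections, and therefore preserves $E$.

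By Lemmas \ref{descent}(2) and \ref{bochner}(2), the image of $H^0(X,\End Q)$ in $H^0(X,\End N)$ is isomorphic as an algebra to $\CC^\ell$, for some $\ell\geq1$. Choose an endomorphism of $Q$ with image $(1,2,\ldots,\ell)$. Its characteristic polynomial is constant. Let $p_i$ be its spectral projector for the eigenvalue $i$. Then $p_i$ induces the $i$-th primitive idempotent of $\CC^\ell$.

Outside an analytic subset of codimension at least two, $E$ is a subbundle and $e\longmapsto(\nabla e\bmod E)$ is a bundle map $E\longrightarrow T^*X\otimes N$. For $e\in\fa$, its value is a constant linear combination of the $p_i$, because $\nabla e$ is a global endomorphism of $Q$. The images of the $p_i$ in $T^*X\otimes N$ are pointwise independent, and $\fa$ spans $E$ generically. This defines the $\lambda_i$ outside that subset. They extend by Hartogs' theorem, and \eqref{sff} holds everywhere because $E$ is saturated.
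\end{proof}

\begin{theorem}\label{regular}
The sheaf $\cG$ is a subbundle of $TX$, and its leaves are compact with finite holonomy. Let $\pi:X\longrightarrow B$ be the projection to the orbifold of leaves. There is a bimeromorphic morphism $W\longrightarrow B$, which identifies the orbifolds $\cW$ and $B$ near the general point of every divisor of $W$ that is not null.
\end{theorem}

\begin{proof}
Let $E'\subset E$ be generated by the images of all global homomorphisms $\sigma:Q^{\otimes m}\longrightarrow E$, with $m\geq0$. It is coherent and contains $\fa$, so its saturation is $E$. For such a $\sigma$, the transverse tensor $\nabla\sigma-\sum(\lambda_i\circ\sigma)\otimes p_i$ again takes values in $E$, by \eqref{sff}. Consequently
$$
\nabla'_Ze=\nabla_Ze-\sum_i\lambda_i(e)\,p_iZ
$$
defines a holomorphic connection on $E'$. A coherent sheaf with a holomorphic connection is locally free, since its Fitting ideals are stable under all derivations. We claim that $E'\longrightarrow Q$ is injective on every fiber.

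All these data descend to the local leaf spaces of $\cF$. Suppose that injectivity fails at a point $x$ of such a space $U$. Take coordinates centered at $x$, with Euler field $\zeta=\sum z_j\partial_j$. Radial parallel transport of a nonzero vector of the kernel gives a section $e\neq0$ of $E'$ which vanishes at $x$ as a vector field, and which satisfies $\nabla'_\zeta e=0$. Thus
\begin{equation}\label{radial}
\nabla_\zeta e=\sum_i\lambda_i(e)\,p_i\zeta.
\end{equation}
Let $e_0$ be the lowest order homogeneous part of $e$, of degree $a\geq1$. The lowest order part of $\nabla_\zeta e$ is $ae_0$. By \eqref{radial}, $p_i(x)e_0\neq0$ for some $i$. Applying $p_i$ to \eqref{radial}, we see that the section $e'=p_ie$ of $E$ has lowest order part $h\zeta_i$, where $h$ is a nonzero homogeneous polynomial and $\zeta_i=p_i(x)\zeta$.

Take a basic tensor coming from a nonzero section of $k(K_W+\Delta)$, and compose its first slot with $p_i$. Since $p_i$ is nonzero on $N$, this gives a basic tensor $\tau\neq0$ with $\tau(p_i\,\cdot\,,\ldots)=\tau$. It is annihilated and preserved by $\fa$. As $e'$ is a meromorphic combination of elements of $\fa$, it too annihilates and preserves $\tau$. Hence the lowest order part $\tau'$ of $\tau$ at $x$ is annihilated and preserved by $h\zeta_i$, and therefore by $\zeta_i$.

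Make a linear change of coordinates so that $\zeta_i=\sum_{j\leq b}z_j\partial_j$. Each monomial $z^I\,dz_{j_1}\otimes\cdots\otimes dz_{j_m}$ occurring in $\tau'$ has $j_1\leq b$. So it is an eigenvector of $L_{\zeta_i}$ with a positive eigenvalue. This contradicts $L_{\zeta_i}\tau'=0$. The claim is proved. Thus $E=E'$ and $\cG$ are subbundles.

The images under $\nu$ of the general fibers of $f$ are compact leaves of $\cG$, and their union is dense. Their volumes for a Hermitian metric on $X$ are bounded. Indeed, the fibers of the equidimensional map $f$, counted with multiplicities, form a continuous family of cycles over the compact manifold $W$ \cite{Ba}. The volume of leaves is lower semicontinuous, so all leaves have bounded volume and are compact. By \cite{Ep}, this implies that their holonomy groups are finite. Reeb stability makes the leaf space $B$ a compact complex orbifold, whose charts are transversals with their holonomy groups.

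The map $\pi\circ\nu$ is constant on the general fiber of $f$. Since $f$ is open, it is constant on every fiber. It therefore induces a generically injective holomorphic surjection $W\longrightarrow B$. A divisor $D\subset W$ which is not null is visible. Its image in $B$ is then the image of a divisor of $X$, so it is a divisor, because $\pi$ is equidimensional. Hence $W\longrightarrow B$ is an isomorphism at the general point of $D$. Finally, $\pi$ lifts locally to submersions onto the charts of $B$, so $m_D$ is the order of the isotropy group there.
\end{proof}

\section{Affine connections and fundamental group}\label{s4}

The endomorphisms induced by the $p_i$ on $N$ are constant along $\cG$, so they define projectors of the orbifold tangent bundle $TB$. Write $p=p_1$, let $T_1\subset TB$ be its image, and let $r\geq1$ be the rank of $T_1$. The next lemma is an analogue of the relation between Chern classes imposed by a holomorphic projective connection \cite{KO}.

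\begin{lemma}\label{chern}
The bundle $T_1$ has a smooth connection, compatible with its holomorphic structure, such that the $(1,1)$-part $\Theta$ of the curvature satisfies
$$
(r+1)\tr(\Theta\wedge\Theta)-\tr\Theta\wedge\tr\Theta\in{\rm Im}\,\dbar.
$$
\end{lemma}

\begin{proof}
Let $\cL\subset{\rm S}^2T^*B\otimes TB$ consist of the tensors
$$
(Z,Z')\longmapsto\sum_i\big(a_i(Z)\,p_iZ'+a_i(Z')\,p_iZ\big),\qquad a_i\in T^*B.
$$
Such a tensor determines each $a_i$, by taking the trace on the image of $p_i$. So $\cL$ is a holomorphic subbundle.

A transversal $\Sigma$ to $\cG$ carries a holomorphic connection $\nabla^\Sigma$, obtained by projecting $\nabla$ along $\cG$. We claim that these connections agree modulo $\cL$ under holonomy. It suffices to check this in a local leaf space $U$ of $\cF$. Take coordinates $(z^a,y^\alpha)$ on $U$ such that the $\partial_\alpha$ span $E$. By \eqref{sff}, the Christoffel symbols satisfy
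$$
\Gamma^c_{\alpha\beta}=0,\qquad\Gamma^c_{a\alpha}=\sum_i\lambda_i(\partial_\alpha)(p_i)^c_a.
$$
If $\Sigma$ is the graph $y=s(z)$, the symbols of $\nabla^\Sigma$ are
$$
\Gamma^c_{ab}+\Gamma^c_{a\alpha}\partial_bs^\alpha+\Gamma^c_{b\alpha}\partial_as^\alpha\equiv\Gamma^c_{ab}(z,s(z))\pmod{\cL}.
$$
For $Y=Y^\alpha\partial_\alpha\in\fa$, the Killing equation gives
$$
Y(\Gamma^c_{ab})+\Gamma^c_{a\alpha}\partial_bY^\alpha+\Gamma^c_{b\alpha}\partial_aY^\alpha=0.
$$
Since $\fa$ spans $E$ generically, the class of $(\Gamma^c_{ab})$ modulo $\cL$ does not depend on $y$. This proves the claim.

Averaging over the isotropy groups and using a partition of unity, we get a smooth connection $\widehat\nabla$ on $TB$ which differs in each chart from $\nabla^\Sigma$ by a smooth section of $\cL$. In a chart,
\begin{equation}\label{eta}
p\widehat\nabla_ZZ'=p\nabla^\Sigma_ZZ'+\eta(Z)\,pZ'+\eta(Z')\,pZ
\end{equation}
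for a smooth $(1,0)$-form $\eta$. These forms differ by holomorphic forms on overlaps. So $\alpha=\dbar\eta$ and $\gamma=\dbar(\eta\circ p)$ are global $\dbar$-closed forms.

The expression $p\widehat\nabla_Z((1-p)Z')$ is a global tensor. By \eqref{eta}, its trace in $Z$ is a global $(1,0)$-form, locally equal to $r\,\eta\circ(1-p)$ plus a holomorphic form. Hence $\alpha-\gamma$ is $\dbar$-exact.

Give $T_1$ the connection $p\widehat\nabla$. Take a holomorphic frame $(e_j)$ of $T_1$, write $pZ=\sum e^j(Z)e_j$, and put $\beta_j=\dbar(\eta(e_j))$. Then $\Theta^i_j=\alpha\,\delta^i_j+\beta_j\wedge e^i$ and $\gamma=\sum\beta_j\wedge e^j$. Therefore
$$
\tr\Theta=r\alpha+\gamma,\qquad\tr(\Theta\wedge\Theta)=r\alpha^2+2\alpha\wedge\gamma-\gamma^2.
$$
The form in the statement equals $(\alpha-\gamma)\wedge(r\alpha+(r+2)\gamma)$, which is $\dbar$-exact.
\end{proof}

We use Simpson's theorem in the following form. Its last assertion holds because unitary local systems correspond to Higgs bundles with zero Higgs field.

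\begin{theorem}[{\cite[Theorem 1, Proposition 3.4]{Si1}, \cite[Section 1]{Si2}}]\label{thSi}
Let $(H,\theta)$ be a stable Higgs bundle of rank $k$ on a compact K\"ahler manifold $(M,\omega)$ of dimension $d$. If $d\geq2$, assume that $(2k\,{\rm ch}_2(H)-c_1(H)^2)\cdot[\omega]^{d-2}=0$. Then $H$ has a Hermitian--Yang--Mills metric, unique up to a constant factor, and the sum of its Chern connection and $\theta+\theta^*$ induces a flat connection on $\End(H)$. If this flat connection has finite monodromy, then ${\rm ad}\,\theta=0$.
\end{theorem}

\begin{theorem}\label{main}
Let $X$ be any compact complex manifold with a holomorphic affine connection. Then $\pi_1(X)$ has a finite dimensional complex representation with infinite image.
\end{theorem}

\begin{proof}
Suppose not. Then \eqref{fin} holds, and after passing to the cover given by Lemma \ref{cover}, all the preceding results apply.

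Blow up $W$ to a projective manifold $\widehat W$ on which the inverse image of the locus of nontrivial isotropy of $B$ lies in a simple normal crossing divisor. Let $m_0$ be a multiple of the orders of all the isotropy groups. Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM} gives a finite Galois cover $M\longrightarrow\widehat W$, with $M$ a projective manifold, whose ramification orders over this divisor are multiples of $m_0$. Let $\Gamma$ be its group, and $q:M\longrightarrow B$ the composite map.

The map $q$ lifts locally to the charts of $B$. Indeed, over a polydisc in $\widehat W$ with the divisor removed, a chart pulls back to an unramified cover. This cover is trivialized by extracting $m_0$-th roots of the equations of the components, and such roots exist locally on $M$. The resulting lift extends by Riemann's theorem. Two lifts differ by a unique element of the group of the chart. Consequently, orbifold bundles, connections and forms on $B$ pull back to $\Gamma$-equivariant ones on $M$.

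Following Simpson's construction of uniformizing Higgs bundles \cite{Si1}, put
$$
H=\cO_M\oplus q^*T_1,\qquad\theta_Z(h,v)=\big(0,\,h\cdot p(dq(Z))\big).
$$
This is a $\Gamma$-equivariant Higgs bundle of rank $r+1$. The forms in Lemma \ref{chern} compute the Chern character in Dolbeault cohomology. As $M$ is projective, we get $2(r+1){\rm ch}_2(H)=c_1(H)^2$.

We now check stability. Denote also by $P$ its pull-back to $M$, and by $\mu_P$ the slope with respect to $P^{d-1}$. The maximal destabilizing subsheaf of $q^*TB$ (see \cite[Section 2]{CP}) is $\Gamma$-invariant. So it agrees generically with the pull-back of a saturated subsheaf of $T\cW$. By Theorem \ref{regular}, the two also agree at the general point of every divisor of $M$ of nonzero $P$-degree. The same is true of $q^*TB$ and $T\cW$ themselves. Lemma \ref{bochner}(1) now shows that $q^*TB$ is semistable of negative slope. Hence so is its direct summand $q^*T_1$.

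The map $p\circ dq$ is generically surjective. Therefore a $\theta$-invariant subsheaf $S\subset H$ with $0<{\rm rank}\,S\leq r$ lies in $q^*T_1$, and
$$
\mu_P(S)\leq\mu_P(q^*T_1)<\frac r{r+1}\,\mu_P(q^*T_1)=\mu_P(H).
$$
Choose a $\Gamma$-invariant ample divisor $A$ such that $q^*T_1$ embeds in a sum of copies of $\cO(A)$. Then $({\rm rank}\,S)A-c_1(S)$ is effective. So for $0<\delta\leq1$ we have $\mu_{P+\delta A}(S)\leq\mu_P(S)+C\delta$, with $C$ independent of $S$. Thus $(H,\theta)$ is stable for the ample class $P+\delta A$ when $\delta$ is small.

Apply Theorem \ref{thSi} with a $\Gamma$-invariant K\"ahler form in this class. By uniqueness, the flat connection on $\End(H)$ is $\Gamma$-invariant. Its monodromy is infinite, because $\theta$ is nilpotent and nonzero.

It remains to transfer this local system to $X$. Let $B^0\subset B$ be a dense Zariski open subset with trivial isotropy, over which $q$ is an unramified $\Gamma$-cover. The local system descends to $B^0$, with infinite monodromy. The map $X^0=\pi^{-1}(B^0)\longrightarrow B^0$ is a smooth fiber bundle with connected fibers. So the pull-back $\mathbb L$ to $X^0$ also has infinite monodromy.

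A prime divisor contained in $X\setminus X^0$ maps onto a divisor of $B$. Near a general point of the latter, $\widehat W\longrightarrow B$ is an isomorphism of spaces. In a transverse coordinate $w$, the chart of $B$ is $w=z^m$ and the map $q$ is $w=y^e$, where $m$ divides $e$ and $z=y^{e/m}$. The bundle $H$ is pulled back from the chart. So the subgroup of the inertia group which fixes $z$ acts trivially on the fibers of $\End(H)$ along $y=0$, and hence on the local flat sections. The local system therefore descends to the whole chart. Since $\pi$ lifts locally to the chart, $\mathbb L$ has trivial monodromy around the divisor.

Thus $\mathbb L$ extends to the complement in $X$ of an analytic subset of codimension at least two. This complement has the same fundamental group as $X$, and we have contradicted \eqref{fin}.
\end{proof}

\section{Local homogeneity and rigid geometric structures}\label{s5}

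A geometric structure is {\it locally homogeneous} if its local Killing fields span every tangent space. Our first example is a complex version of the classical pp-wave metrics, with a theta function as profile.

\begin{theorem}\label{ex1}
For each $n\geq5$ there is a compact complex $n$-fold with a holomorphic Riemannian metric whose curvature vanishes along a nonempty hypersurface but not identically. This metric is not locally homogeneous.
\end{theorem}

\begin{proof}
Taking products with flat tori, we may assume that $n=5$. Put $i=\sqrt{-1}$, $\kappa=2+\sqrt3$ and $\sigma=i\log\kappa/2\pi$. On $\CC^3$, with coordinates $(z,w,v)$, consider the group of translations $\Lambda=\ZZ\times(\ZZ+\sigma\ZZ)^2$ and the affine map
$$
\gamma(z,w,v)=(z+i,\;w+2z+i,\;v-2w-2z).
$$
The map $\gamma$ normalizes $\Lambda$ and increases ${\rm Im}\,z$ by one, while $\Lambda$ is a lattice in the real hyperplane ${\rm Im}\,z=0$. So $\Gamma=\Lambda\rtimes\langle\gamma\rangle$ acts freely, properly and cocompactly on $\CC^3$. It preserves $dw^2+2\,dz\,dv$. The coefficient of $\sigma$ in the $w$-component is a $\gamma$-invariant homomorphism $\Lambda\longrightarrow\ZZ$. Extend it to $j:\Gamma\longrightarrow\ZZ$ by $j(\gamma)=0$.

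Let $T$ be the quotient of $\CC^2$, with coordinates $(x,y)$, by the lattice
$$
\{(a+ib,\,a'+ib')\mid a,b\in\ZZ[\sqrt3]\},
$$
where the prime denotes Galois conjugation. The map $(x,y)\longmapsto(\kappa x,\kappa^{-1}y)$ is an automorphism of $T$. Let $\Gamma$ act on $T$ by its powers, through $j$. Then $X=(\CC^3\times T)/\Gamma$ is a compact complex fivefold.

Let $\vartheta$ be the Jacobi theta function, with $\vartheta(z+1)=\vartheta(z)$ and $\vartheta(z+i)=e^{\pi-2\pi iz}\vartheta(z)$. The function $h=\vartheta(z)^4e^{4\pi iw}$ is invariant under $\gamma$, and $\lambda\in\Lambda$ multiplies it by $\kappa^{-2j(\lambda)}$. Hence
$$
g=dw^2+2\,dz\,dv+2\,dx\,dy+h(z,w)\,dx^2
$$
descends to $X$. Its determinant is a nonzero constant.

Along the zeros of $\vartheta$, the metric $g$ has the same two-jet as a flat metric, so its curvature vanishes there. On the other hand, the component $R_{wxwx}$ equals $\frac12\partial_w^2h=-8\pi^2h$ up to sign, so it is not identically zero.
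\end{proof}

Let $R^k(X)$ be the bundle of $k$-jets of local biholomorphisms $(\CC^n,0)\longrightarrow X$, and let $D^k$ be its structure group. A {\it holomorphic geometric structure of affine type} is an equivariant holomorphic map from $R^k(X)$ to an affine $D^k$-variety. It is {\it rigid} if its local automorphisms are determined by their jets of some fixed order at any point \cite{Gr,BD1}.

The next example is a nonisotrivial family of tori, as it must be by \cite[Theorem 5.1]{BCDG}. Families of this kind go back to Blanchard \cite{Bl} and Sommese \cite{So}. Fei \cite{Fe} used them over curves to obtain trivial canonical bundle.

\begin{theorem}\label{ex2}
There is a simply connected compact complex fivefold with trivial canonical bundle which admits a holomorphic rigid geometric structure of affine type.
\end{theorem}

\begin{proof}
Let $B\subset\mathbb P^3$ be the Fermat sextic. It is simply connected, and $K_B=\cO_B(2)$. The six lines $x_0=\zeta x_1$, $x_2=\zeta x_3$, with $\zeta^6=-1$, are disjoint and have self-intersection $-4$. So the Picard number is at least six. Choose six line bundles whose classes are part of a basis of $H^2(B,\ZZ)$. The associated principal $(\CC^*)^6$-bundle $M\longrightarrow B$ is simply connected, by the homotopy exact sequence.

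Let $V=\bigwedge^2\CC^4$, with the quadratic form $v\wedge v$. Choose a positive definite real form of $V$ and a lattice $\Lambda$ in it, and identify $A=V/\Lambda$ with $(\CC^*)^6$. For $b\in B$, the three dimensional subspace $G_b=b\wedge\CC^4$ is isotropic, so it contains no nonzero real vector. Hence $\Lambda$ maps to a lattice in $E_b=V/G_b=\bigwedge^2(\CC^4/b)$.

Dividing each fiber $M_b$ by $G_b$ gives a compact complex fivefold $\pi:X\longrightarrow B$ with an action of $A$. Locally over $B$ it is isomorphic to $E/\Lambda$. The bundle $M\longrightarrow X$ has contractible fibers, so $X$ is simply connected. Since $\det E=\cO_B(2)$, the bundle $K_X=\pi^*(K_B\otimes\det E^*)$ has a nowhere vanishing section $\Omega$.

Each $v\in V$ defines a section of $E$, and the map $V\longrightarrow J^1(E)_b$ to one-jets is injective for every $b$. Indeed, a section vanishing at $b$ comes from some $v=b\wedge w$, and its derivative is $\dot b\longmapsto-\dot b\wedge w\in\bigwedge^2(\CC^4/b)$. If this vanishes on the plane $T_bB$, then $v=0$.

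It follows that the two-jets of local sections of $\pi$, taken modulo $A$, form a holomorphic affine bundle $\mathcal J\longrightarrow B$ modelled on $J^2(E)/V$. Moreover,
\begin{equation}\label{symbol}
{\rm S}^2T_b^*B\otimes E_b\longrightarrow J^2(E)_b/V\quad\text{is injective.}
\end{equation}
Let $\mathcal A$ be the vector bundle of fiberwise affine functions on $\mathcal J$. As $K_B$ is ample, $\mathcal A\otimes K_B^m$ is globally generated for some $m\geq3$.

Let $a$ be a global section of this bundle. For $\xi\in R^2(X)$, let $\xi'$ be its restriction to $\CC^2\subset\CC^5$, and let $\delta(\xi)\in\bigwedge^2TB$ be the Jacobian of $\pi\circ\xi'$. When $\delta(\xi)\neq0$, put
$$
F_a(\xi)=\big\langle a\big([\xi'\circ(\pi\circ\xi')^{-1}]\big),\,\delta(\xi)^{\otimes m}\big\rangle.
$$
In local coordinates, the first and second derivatives of $\xi'\circ(\pi\circ\xi')^{-1}$ are polynomials in the derivatives of $\xi$, divided by $\delta^3$. So $F_a$ extends holomorphically to $R^2(X)$, and is polynomial of bounded degree on the fibers. The map sending $\xi$ to the function $g\longmapsto F_a(\xi g)$ is therefore equivariant, with values in a finite dimensional submodule of $\CC[D^2]$. Let $\phi$ consist of these maps, for $a$ running through a basis, together with the one-jet of $\xi^*\Omega$ at the origin. This is a holomorphic geometric structure of affine type and of order two.

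Suppose that a two-jet ${\rm id}+h$ at $x\in X$, with $h\in{\rm S}^2T_x^*X\otimes T_xX$, preserves $\phi$ at $x$. Consider a local section of $\pi$ through $x$, with tangent plane $H$. The jet ${\rm id}+h$ does not change $\delta$, and it changes the two-jet of this section by $h|_H$ modulo $H$. By \eqref{symbol} and global generation, $h(v,v)\in H$ for all $v\in H$. As $H$ is an arbitrary plane transverse to the fiber, $h(v,v)$ is proportional to $v$ for every $v$. So $h(v,v)=l(v)v$ for a linear form $l$. Invariance of the one-jet of $\Omega$ says that the divergence $6l$ of this vector field vanishes. Thus $h=0$.

Now let $h$ be homogeneous of degree $k\geq3$, and suppose that the $k$-jet ${\rm id}+h$ preserves $\phi$ to order $k-2$ at $x$. The term of degree $k-2$ in the variation of $\phi$ is the infinitesimal action of the second derivative of $h$ on the value of $\phi$ at $x$. So each partial derivative of $h$ of order $k-2$ is a quadratic map as in the previous paragraph, and hence is zero. Thus again $h=0$. By induction on $k$, a local automorphism of $\phi$, or even a formal one, is determined by its one-jet at any point. Therefore $\phi$ is rigid.
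\end{proof}

\end{document}
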